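\documentclass[notitlepage,oneside]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{definition}
\newtheorem{thma}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{defn}[lemma]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathbb T}
\newcommand{\cP}{\mathcal P}
\newcommand{\one}{\mathbf 1}
\newcommand{\ud}{\,\mathrm d}

\begin{document}

\title{The Existence of Designs with Arbitrary Block Size and Small Index}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for each fixed $t$, the divisibility conditions suffice for the existence of a $t$-$(v,k,\lambda)$ design whenever $t<k\le v/2$ and $\lambda\ge Ck^{t-1}\log^2v$. We also find the logarithm of the number of such designs asymptotically. For balanced incomplete block designs the condition is $\lambda\ge Ck\log^2v$, and Fisher's inequality shows that the factor $k$ is needed. The proof builds the incidence matrix one row at a time, using a lower bound for the return probability of a lattice random walk whose number of steps exceeds its dimension only by logarithmic factors.
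\end{abstract}

\section{Introduction}

The subject of this paper is the existence and enumeration of block designs whose block size is allowed to grow with the number of points. Montgomery \cite{montgomery}, following de Launey and Levin \cite{dll}, counted the incidence matrices of balanced incomplete block designs by estimating the return probability of a random walk. His formula applies when the number of points and the block size are fixed, and he suggested that sharper estimates might settle open existence questions. Our goal is an existence theorem that holds for every block size and every strength, almost down to the point where such formulas stop predicting that any design exists.

\begin{defn}
A $v\times b$ matrix of 0's and 1's is an \emph{incidence matrix of a $t$-$(v,k,\lambda)$ design} if
\begin{itemize}
\item every column has sum $k$, and
\item any $t$ distinct rows have a 1 together in exactly $\lambda$ columns.
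\end{itemize}
The rows are called \emph{points} and the columns, viewed as $k$-subsets of $[v]$, are called \emph{blocks}. The design is \emph{simple} if its blocks are distinct.
\end{defn}

The case $t=2$ is that of balanced incomplete block designs (BIBDs). Our $b$ is called $t$ in \cite{montgomery}. In a design, a set of $i\le t$ points lies in exactly
\begin{equation}\label{lambda_i}
\lambda_i=\lambda\binom{v-i}{t-i}\Big/\binom{k-i}{t-i}
\end{equation}
blocks. Thus $b=\lambda_0$, and we write $r=\lambda_1$. The index $\lambda$ is \emph{admissible} if all the $\lambda_i$ are integers. Since the complements of the blocks also form a design, we consider only $k\le v/2$.

Admissibility is known to be sufficient in several ranges. Graver and Jurkat \cite{gj} and Wilson \cite{wilson73} proved this when $\lambda$ is large in terms of $v$. For fixed $k$ and large $v$, it was proved by Wilson \cite{wilson75} for $t=2$ and by Keevash \cite{keevash} for all $t$; see \cite{gklo,dp} for other proofs and \cite{keevash_count} for enumeration. For unrestricted $k$, the closest result that we know is due to Kuperberg, Lovett and Peled \cite{klp}. They prove existence, and an asymptotic formula, for simple designs with at least $(cv/t)^{ct}$ blocks, where $c$ is an absolute constant. As in \cite{montgomery}, their walk takes one step for each block in a space of dimension $\binom vt$, and the analysis needs many more steps than dimensions. The same is true of Davis's recent sharpening \cite{davis} of the work of de Launey and Levin. We will prove the following theorem.

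\begin{thma}\label{main}
For every $t\ge2$ there is a constant $C$ with the following property. Let $t<k\le v/2$, and let $\lambda$ be admissible with
\[ \lambda\ge Ck^{t-1}\log^2v .\]
Then a $t$-$(v,k,\lambda)$ design exists, and the number $\Psi$ of incidence matrices of such designs satisfies
\[ \binom vk^{b}\exp\left(-Cv^t\log^2b\right)\le\Psi\le\binom vk^b .\]
If in addition $b\le\frac12\binom vk^{1/4}$, then there is a simple design with these parameters.
\end{thma}

In terms of blocks, the hypothesis is $b\ge C'v^t(\log^2v)/k$. Once $k$ is much larger than $\log^2v$, the designs can therefore have far fewer blocks than there are constraints on them. If $\lambda/(k^{t-1}\log^2v)\to\infty$, the theorem gives
\begin{equation}\label{logcount}
\log\Psi=[1+o(1)]\,b\log\binom vk .
\end{equation}
An isomorphism class contains at most $b!\,v!$ matrices, so the same formula holds for isomorphism classes when also $\log b=o(\log\binom vk)$. We single out two special cases. The first concerns the quasimultiples of projective planes studied by Jungnickel \cite{jungnickel}.

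\begin{cor}\label{examples}
\leavevmode
\begin{enumerate}
\item[(i)] For every integer $q\ge2$ and every $\lambda\ge Cq\log^2q$, there is a $2$-$(q^2+q+1,q+1,\lambda)$ design.
\item[(ii)] For every $t\ge2$ and every large even $v$, there is a simple $t$-design on $v$ points with block size $v/2$ and $O(v^{t-1}\log^2v)$ blocks.
\end{enumerate}
\end{cor}

The power $k^{t-1}$ has a heuristic explanation. The main term of the formulas in \cite{montgomery,klp} is roughly $\binom vk^b\lambda^{-\binom vt/2}$, and for large $k$ this falls below $1$ when $\lambda$ is of order $k^{t-1}\log k/\log(v/k)$. In Section \ref{S:range} we prove that the exponent $t-1$ cannot be lowered in the existence statement for BIBDs, nor in \eqref{logcount} for any $t$.

To prove Theorem \ref{main}, we insert the points one at a time, as in Baranyai's factorization of the complete hypergraph \cite{baranyai}. Put $s=t-1$. Suppose that the points of $E=[x-1]$ have been distributed among partial blocks $B_1,\dots,B_b\subset E$ in such a way that each $J\subset E$ with $|J|\le t$ lies in exactly $\lambda_{|J|}$ of them. With $u=v-|E|$, a random completion of $B_j$ to a $k$-set contains the next point $x$ with probability $w_j=(k-|B_j|)/u$. If $J\subset E$ and $|J|=i\le s$, then \eqref{lambda_i} gives
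\begin{equation}\label{row_equations}
\sum_{j:\,J\subset B_j}w_j=\frac{(k-i)\lambda_i-(|E|-i)\lambda_{i+1}}{u}=\lambda_{i+1}.
\end{equation}
We may continue if the $w_j$ can be rounded to 0's and 1's without changing any of these sums. There are at most $v^s$ equations, and we will need only $r\ge Cv^s\log^2b$.

The rounding is done one binary digit at a time, following Lov\'asz, Spencer and Vesztergombi \cite{lsv}. Each digit requires signs for which a certain sum of vectors is exactly zero. We find them by Fourier inversion, as is done in \cite{klp} and, for discrepancy problems, in \cite{hr,fs}. With so few steps a Gaussian approximation to the integral is too inaccurate. Instead, we compare every other part of the integral directly with the central part, by means of the Pr\'ekopa--Leindler inequality. The same comparison shows that the signs obey nearly the same exponential moment bounds as independent signs (compare the subgaussian signings of \cite{bdgl}). This keeps the partial blocks random enough for all later rows.

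The paper is arranged as follows. Section \ref{S:lattice} describes the lattice on which the integrand has modulus one, and Section \ref{S:near} describes the points where its modulus can be large. In Section \ref{S:integral} we estimate the integral under a hypothesis that we call richness, and in Section \ref{S:rich} we give a criterion for that hypothesis. Section \ref{S:process} defines and analyzes the rounding process. Theorem \ref{main} is deduced in Section \ref{S:proof}, and its range is discussed in Section \ref{S:range}.

The letters $c$ and $C$ denote positive constants, depending only on $t$ unless otherwise indicated, which may change from line to line. We write $\|y\|$ for the distance from $y\in\R$ to the nearest integer, and $\ell=\log b$. Until Section \ref{S:proof} we assume that $v$ is large in terms of $t$ and that $\lambda\ge k^s$. In particular $b\ge v^s$.

\section{Integer-Valued Polynomials}\label{S:lattice}

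For the moment, let $n,\kappa,s$ be any integers with $0\le s\le\kappa\le n-s$. Let $\Omega$ be the family of $\kappa$-subsets of an $n$-set $V$, with the uniform probability measure. For $J\subset V$, the \emph{monomial} $x_J$ is the function $x_J(A)=\one[J\subset A]$, and its degree is $|J|$. Let $\cP$ be the real span of the monomials of degree at most $s$, viewed as functions on $\Omega$. Let $\Lambda$ be the group of integer-valued members of $\cP$, and put $m=\binom ns$. If $X$ denotes the function $A\mapsto|A|$, then on all subsets of $V$ we have
\begin{equation}\label{raising}
(X-\kappa)x_I=\sum_{a\notin I}x_{I\cup\{a\}}-(\kappa-|I|)x_I .
\end{equation}

We will use coordinates on $\cP$ that go back to the theory of signed designs; see \cite{gj,frankl}.

\begin{defn}
An \emph{$i$-pod} consists of $2i$ distinct points $a_1,a_1',\dots,a_i,a_i'$ and a set $A_0$ of $\kappa-i$ further points. We identify it with the functional
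\[ \Delta f=\sum_{I\subset[i]}(-1)^{i-|I|}f\big(A_0\cup\{a_p:p\in I\}\cup\{a_p':p\notin I\}\big). \]
A \emph{frame} is a choice of an ordering of $V$ for each $i=0,\dots,s$. Use the $i$th ordering to identify $V$ with $[n]$. An $i$-set $J=\{a_1<\dots<a_i\}$ is a \emph{ballot set} if $a_p\ge2p$ for all $p$. For such a set, $\Delta_J$ is the $i$-pod in which $a_p'$ is the $p$th smallest point outside $J$ and $A_0$ consists of the first $\kappa-i$ remaining points.
\end{defn}

Note that $a_p'\le2p-1<a_p$. There are $\binom ni-\binom n{i-1}$ ballot sets of size $i$, and so $m$ in total.

\begin{lemma}\label{basis}
For every frame, $f\mapsto(\Delta_Jf)_J$ is an isomorphism from $\cP$ to $\R^m$ that carries $\Lambda$ onto $\Z^m$. Every member of $\Lambda$ is an integer combination of monomials of degree at most $s$, and the monomials of degree exactly $s$ form a basis of $\cP$.
\end{lemma}

\begin{proof}
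By \eqref{raising} the monomials of degree $s$ span $\cP$, so $\dim\cP\le m$. An $i$-pod annihilates every monomial that misses one of its pairs $\{a_p,a_p'\}$. Hence $\Delta_Jx_{J'}=0$ when $|J'|<|J|$. When $|J'|=|J|$, the value is zero unless $J'$ arises from $J$ by replacing some of the $a_p$ with the smaller points $a_p'$. Also $\Delta_Jx_J=1$. The integer matrix $(\Delta_Jx_{J'})$, indexed by ballot sets, is therefore triangular with unit diagonal in a suitable order. It follows that $\dim\cP=m$, and that $f$ is an integer combination of monomials whenever all $\Delta_Jf$ are integers. Conversely, all $\Delta_Jf$ are integers when $f\in\Lambda$.
\end{proof}

From now on $n=v-2$, $\kappa=k-1$ and $s=t-1$, so $s\le\kappa\le n/2$. Fix $E\subset V$. A \emph{trace} is a set of the form $A\cap E$ with $A\in\Omega$. Let $\cP_E\subset\cP$ be the span of the $x_J$ with $J\subset E$ and $|J|\le s$. Its members can be evaluated on traces. The group $\Lambda_E=\Lambda\cap\cP_E$ is a lattice of full rank in $\cP_E$.

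\begin{lemma}\label{saturation}
Every member of $\cP$ that is invariant under the permutations of $V\setminus E$ lies in $\cP_E$. Every member of $\Lambda_E$ is an integer combination of the $x_J$ with $J\subset E$ and $|J|\le s$.
\end{lemma}

\begin{proof}
Write $X=\sum_{a\in E}x_{\{a\}}$. The average of $x_J$ over the permutations of $V\setminus E$ is a constant multiple of $x_{J\cap E}\binom{\kappa-X}{|J\setminus E|}$, which proves the first claim.

Let $f\in\Lambda_E$. The traces are all the subsets of $E$ whose size lies in some interval $[\alpha,\beta]$. If $\alpha=0$, we discard the monomials of degree greater than $\beta$, and M\"obius inversion shows that the remaining coefficients of $f$ are integers.

Suppose that $\alpha>0$. Then $|E|>n-\kappa$, so $|E|\ge2s$, $\beta=\kappa\ge s$ and $\alpha=|E|-(n-\kappa)\le|E|-s$. We can therefore list the integers of $[\alpha,\beta]$ as $\gamma_0,\gamma_1,\dots$ so that $s\le\gamma_0\le|E|-s$ and every initial segment of the list is an interval. This gives $s-p\le\gamma_p\le|E|-(s-p)$. Put $P_p=\frac1{p!}\prod_{q<p}(X-\gamma_q)$. This polynomial is integer-valued on all subsets of $E$, so it has integer coefficients. It equals $\pm1$ on the sets of size $\gamma_p$.

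Regard $f$ as a polynomial on all subsets of $E$. Suppose that, after subtracting an integer polynomial of degree at most $s$, we have $f=P_pf_p$ with $\deg f_p\le s-p$; this holds for $p=0$. Then $f_p$ is integer-valued on the sets of size $\gamma_p$. By Lemma \ref{basis} with parameters $|E|,\gamma_p,s-p$, a further subtraction makes it vanish on them. By \eqref{raising}, $f_p=(X-\gamma_p)f'+f''$, where $\deg f'<s-p$ and $f''$ is a combination of monomials of degree exactly $s-p$. Lemma \ref{basis} forces $f''=0$, so $f=P_{p+1}f_{p+1}$ with $\deg f_{p+1}\le s-p-1$. We stop when $p>s$ or the list is exhausted. In either case what remains of $f$ vanishes on every trace.
\end{proof}

\section{Polynomials with Nearly Integer Values}\label{S:near}

For $f\in\cP$, define
\[ |f|_2^2=\E f(A)^2,\qquad \sigma(f)^2=\E\|f(A)\|^2 ,\]
where $A$ is uniform on $\Omega$. For an orthonormal basis $(e_i)$ of $\cP$, symmetry gives $\sum_ie_i(A)^2=m$ for every $A$. Consequently $\max|f|\le\sqrt m\,|f|_2$, and a standard Gaussian element $G$ of $\cP$ has $G(A)\sim N(0,m)$ for every $A$.

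A polynomial with small $\sigma(f)$ need not be close to $\Lambda$. We will show that it is close to a polynomial with few non-integer coordinates. We begin on the cube, where $\partial_I$ denotes the iterated difference in the coordinates of $I$.

\begin{lemma}\label{cube}
Let $f$ be a real polynomial of degree at most $s$ on $\{0,1\}^\kappa$, with the uniform measure. For $0\le i\le s$,
\[ \min\Big\{1,\sum_{|I|=i}\E\|\partial_If\|^2\Big\}\le C\,\E\|f\|^2 .\]
\end{lemma}

\begin{proof}
Put $\sigma^2=\E\|f\|^2$. We may assume that $\sigma$ is less than a small constant. We claim that $f$ is an integer-valued function plus a polynomial $\varphi$ of degree at most $s$ with $\E\varphi^2\le C\sigma^2$. This suffices, because Parseval's identity gives $\sum_{|I|=i}\E(\partial_I\varphi)^2\le4^i\binom si\E\varphi^2$. The claim is clear for $s=0$, and we use induction on $s$.

Let $y_J$, $|J|=s$, be the top coefficients of $f$. By averaging, there is a partition of the coordinates into $s$ classes such that the sets $J$ meeting every class contribute at least $s^{-s}$ of the sum $\sum_J\|y_J\|^2$. Let $z,z'$ be independent uniform points of the cube, and let $\zeta=z-z'$. Consider the $2^s$ points that agree with either $z$ or $z'$ on each class. The alternating sum of $f$ over these points is $L=\sum_Jy_J\prod_{a\in J}\zeta_a$, where $J$ runs over the $s$-sets meeting every class. Hence $\E\|L\|^2\le4^s\sigma^2$.

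We bound $\E\|L\|^2$ from below by summing over one class at a time. For any real array $(y_{I,a})$, put $y_I'=\sum_a\zeta_ay_{I,a}$ and $\nu_I=\min\{1,\sum_a\|y_{I,a}\|^2\}$. Since
\[ \E\cos(2\pi y_I')=\prod_a\cos^2(\pi y_{I,a})\le e^{-4\nu_I},\]
we have $\E\|y_I'\|^2\ge c\nu_I$. Reducing the entries modulo 1 to $[-\frac12,\frac12]$ shows that $\E\|y'_I\|^4\le3\nu_I^2$. By the Minkowski and Paley--Zygmund inequalities, with probability at least $c$ we have
\[ \sum_I\|y_I'\|^2\ge c\sum_I\nu_I\ge c\min\Big\{1,\sum_{I,a}\|y_{I,a}\|^2\Big\}. \]
Applying this $s$ times gives $\E\|L\|^2\ge c\min\{1,\sum_J\|y_J\|^2\}$. As $\sigma$ is small, $\sum_J\|y_J\|^2\le C\sigma^2$.

Let $\tilde y_J\in[-\frac12,\frac12]$ be congruent to $y_J$ modulo 1, and put $\varphi_s(z)=\sum_J\tilde y_J\prod_{a\in J}(z_a-\frac12)$. Then $\E\varphi_s^2\le C\sigma^2$. Up to an integer polynomial, $f-\varphi_s$ has degree less than $s$, and $\E\|f-\varphi_s\|^2\le C\sigma^2$. The induction hypothesis completes the proof.
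\end{proof}

To transfer this to $\Omega$, choose $\kappa$ disjoint pairs in $V$ at random. The sets containing one point from each pair form a cube, on which $f\in\cP$ has degree at most $s$. A random point of this cube is uniform on $\Omega$, and a random $i$-dimensional face is a uniform $i$-pod $\Delta$. Since $k^i\le C\binom\kappa i$, Lemma \ref{cube} and Jensen's inequality give
\begin{equation}\label{pod_bound}
\E\min\{1,k^i\|\Delta f\|^2\}\le C\sigma(f)^2 .
\end{equation}

\begin{defn}
Let $M_i=\lceil k^{i/2}\rceil$. Given a frame, we call $f^\circ\in\cP$ \emph{$q$-sparse} if $M_{|J|}\Delta_Jf^\circ\in\Z$ for every ballot set $J$, and at most $q$ of the numbers $\Delta_Jf^\circ$ are non-integers.
\end{defn}

By Lemma \ref{basis}, there are at most $(mk^s+1)^q\le b^{3q}$ such polynomials modulo $\Lambda$.

\begin{lemma}\label{structure}
Let $f\in\cP$ with $\sigma(f)\le\sigma$. For at least half of all frames, $f=f^\circ+\varphi$, where $f^\circ$ is $Cm\sigma^2$-sparse and $|\varphi|_2\le C\sigma$.
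\end{lemma}

\begin{proof}
Put $f_s=f$. We treat the degrees $i=s,\dots,0$ in turn, choosing the $i$th ordering at random when we reach it. Suppose that $\sigma(f_i)\le C\sigma$. For each ballot $i$-set $J$, round $\Delta_Jf_i$ to a nearest multiple of $1/M_i$, and let $\psi_J$ be the original value minus the rounded one. For fixed positions $J\subset[n]$, the pod $\Delta_J$ is uniform. By \eqref{pod_bound}, the rounded value is a non-integer with probability at most $C\sigma^2$, and $\E\psi_J^2\le Ck^{-i}\sigma^2$.

Solve the triangular system of Lemma \ref{basis} to find coefficients $y_J$, supported on ballot $i$-sets, with $\Delta_J(\sum_{J'}y_{J'}x_{J'})=\psi_J$ for all ballot $i$-sets $J$. Every point $a_p'$ lies in $[2s]$. Hence $y_J$ is a combination, with bounded coefficients, of the boundedly many $\psi_{J'}$ with $J'\subset J\cup[2s]$. It follows that $\E\sum_Jy_J^2\le C(n/k)^i\sigma^2$.

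Let $y'$ be the orthogonal projection of $y$ onto the vectors, indexed by all $i$-sets, that satisfy $\sum_{J\supset I}y'_J=0$ for every $(i-1)$-set $I$. Put $\varphi_i=\sum_Jy_J'x_J$. By \eqref{raising}, this differs from $\sum_Jy_Jx_J$ by a function of degree less than $i$, so $\Delta_J\varphi_i=\psi_J$. For $I\subset J$, inclusion and exclusion give $\sum_{J':J'\cap J=I}y'_{J'}=(-1)^{i-|I|}y'_J$. The number $\E x_Jx_{J'}$ depends only on $|J\cap J'|$ and is at most $(\kappa/n)^i$. Therefore $|\varphi_i|_2^2\le(2\kappa/n)^i\sum_J(y'_J)^2$, and $\E|\varphi_i|_2^2\le C\sigma^2$.

By Markov's inequality, with probability at least $1-1/(2t)$ we have $|\varphi_i|_2\le C\sigma$ and at most $Cm\sigma^2$ of the rounded values are non-integers. We then continue with $f_{i-1}=f_i-\varphi_i$, which has $\sigma(f_{i-1})\le C\sigma$. Later steps subtract polynomials of degree less than $i$, so they leave the values on $i$-pods unchanged. Finally take $\varphi=\sum_i\varphi_i$.
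\end{proof}

The next lemma uses the dual Sudakov inequality \cite{ptj}. It states that for any norm $\mathcal N$ on a Euclidean space, the Euclidean ball of radius $\rho$ can be covered by $\exp(C\rho^2(\E\mathcal N(G))^2/\delta^2)$ sets of $\mathcal N$-diameter at most $\delta$. Here $G$ is a standard Gaussian and $C$ is absolute.

\begin{lemma}\label{covering}
For $0<\delta\le1/4$ there are positive constants $c_\delta,C_\delta$, depending on $t$ and $\delta$, with the following properties.
\begin{enumerate}
\item[(i)] If $f\in\cP_E$ and $m\sigma(f)^2\le c_\delta$, then $\max|f-g|\le\delta$ for some $g\in\Lambda_E$.
\item[(ii)] Fix at most $b$ traces $A_j$. Call $f,f'\in\cP_E$ \emph{$\delta$-close} if there is $g\in\Lambda_E$ with $|(f-f'-g)(A_j)|\le\delta$ for all $j$. If $\mathcal F\subset\cP_E$ and $\sigma(f)\le\sigma$ on $\mathcal F$, then every member of $\mathcal F$ is $\delta$-close to one of at most $2\exp(C_\delta m\ell\sigma^2)$ fixed members of $\mathcal F$.
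\end{enumerate}
\end{lemma}

\begin{proof}
In (i), Lemma \ref{structure} gives $f^\circ\in\Lambda$ and $\max|\varphi|\le C\sqrt m\,\sigma(f)\le\delta$. Then $f^\circ(A)$ is the integer nearest to $f(A)$, so it depends only on $A\cap E$. By Lemma \ref{saturation}, $f^\circ\in\Lambda_E$.

For (ii), it suffices to bound the size of a finite subset of $\mathcal F$ with no two members $\delta$-close. There is a frame for which Lemma \ref{structure} applies to at least half of this subset. Choose $m$ members of $\Omega$ on which no nonzero element of $\cP$ vanishes identically. Let $\mathcal T$ consist of these sets, their images under the transpositions of $V\setminus E$, and one member of $\Omega$ with trace $A_j$ for each $j$. Then $|\mathcal T|\le2b^3$, so $\E\max_{\mathcal T}|G|\le C\sqrt{m\ell}$. The ball $|\varphi|_2\le C\sigma$ is thus covered by $\exp(Cm\ell\sigma^2/\delta^2)$ sets of diameter at most $\delta$ in the maximum norm on $\mathcal T$. There are at most $\exp(Cm\ell\sigma^2)$ choices of $f^\circ$ modulo $\Lambda$.

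Suppose that $f$ and $f'$ have the same $f^\circ$ modulo $\Lambda$ and that their parts $\varphi$ lie in the same covering set. Then $f-f'=g+h$, where $g\in\Lambda$ and $|h|\le\delta$ on $\mathcal T$. For a transposition $\pi$ of $V\setminus E$, the function $g\circ\pi-g=h-h\circ\pi$ is an integer of absolute value at most $2\delta$ on each of the $m$ chosen sets. It is therefore zero. By Lemma \ref{saturation}, $g\in\Lambda_E$, so $f$ and $f'$ are $\delta$-close and hence equal.
\end{proof}

\section{Bounds on the Integral}\label{S:integral}

Let $(A_j)_{j\in S}$ be a family of at most $b$ traces, with repetitions allowed. For $f\in\cP_E$ we abbreviate $f(A_j)$ to $f_j$, and we put $Q_S(f)=\sum_{j\in S}\|f_j\|^2$. The small constant $\varepsilon_0$ below depends only on $t$, and is chosen to meet the requirements of the two proofs in this section.

\begin{defn}
The family $S$ is \emph{rich} if
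\[ m\ell\,\sigma(f)^2\le\varepsilon_0\,(Q_S(f)+1)\qquad\text{for all }f\in\cP_E .\]
It is \emph{even} if $\sum_{j\in S}g_j$ is even for all $g\in\Lambda_E$. A signing $\xi\in\{-1,1\}^S$ is \emph{balanced} if $\sum_{j\in S}\xi_jf_j=0$ for all $f\in\cP_E$.
\end{defn}

Informally, a family is rich if every polynomial with nearly integer values on it has nearly integer values on most of $\Omega$.

\begin{lemma}\label{spanning}
If $S$ is rich, then every homomorphism $\Lambda_E\to\Z$ is an integer combination of the evaluations $g\mapsto g_j$, $j\in S$.
\end{lemma}

\begin{proof}
Suppose that $f\in\cP_E$ and $Q_S(f)=0$. Provided that $\varepsilon_0\le c_{1/4}$, Lemma \ref{covering}(i) gives $f=g+h$ with $g\in\Lambda_E$ and $\max|h|\le1/4$. Then $h$ vanishes on $S$. The same reasoning applies to every real multiple $ah$, so $\|ah(A)\|\le1/4$ for all $a$ and $A$. Hence $h=0$. The evaluations therefore generate a lattice whose dual is $\Lambda_E$.
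\end{proof}

\begin{prop}\label{balancing}
Suppose that $S$ is even and contains five disjoint rich subfamilies. Then at least $2^{|S|}b^{-2v^s}$ signings of $S$ are balanced, and a uniformly random balanced signing satisfies
\begin{align}
\E\prod_{j\in S}(1+y_j\xi_j)^{3/4}&\le1+b^{-4}&&\text{for all }y\in[-1,1]^S,\label{moment}\\
\E\exp\Big(\sum_{j\in S}a_j\xi_j\Big)&\le(1+b^{-4})\exp\Big(\sum_{j\in S}a_j^2\Big)&&\text{for all }a\in\R^S.\label{subgaussian}
\end{align}
\end{prop}

\begin{proof}
Put $\theta=15/16$. The ratio $(\theta\log\cosh a-\log\cosh\theta a)/\tanh^2\theta a$ is positive for $a>0$, and it has positive limits at $0$ and at $\infty$. We can therefore fix $\varepsilon>0$ with
\begin{equation}\label{cosh}
\cosh(\theta a)\,e^{2\varepsilon\tanh^2\theta a}\le(\cosh a)^\theta\qquad(a\in\R).
\end{equation}
Next fix $0<\delta\le1/4$ with $\tan^2(\pi\delta/2)\le2\varepsilon$, and then $\delta'>0$ with $8\delta'/\delta\le\varepsilon$ and $512\delta'/\delta^3\le1/4$. We take $\varepsilon_0$ small in terms of these constants and $t$.

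\medskip
\emph{Fourier inversion.} Normalize Lebesgue measure on $\cP_E$ so that the torus $\T=\cP_E/\Lambda_E$ has measure 1. Because $S$ is even, $f\mapsto\exp(\pi i\sum_j\xi_jf_j)$ is a character of $\T$ for every signing $\xi$. It is trivial exactly when $\xi$ is balanced. For $a\in\R^S$ and $\tau_j=\tanh a_j$, we obtain
\begin{equation}\label{inversion}
\sum_{\xi\text{ balanced}}e^{a\cdot\xi}=\prod_j(2\cosh a_j)\int_\T\prod_j(\cos\pi f_j+i\tau_j\sin\pi f_j)\ud f .
\end{equation}
The $j$th factor of the integrand has modulus $\Gamma_j(f_j)$, where $\Gamma_j(y)^2=1-(1-\tau_j^2)\sin^2\pi y$. Define
\[ K=\{f\in\cP_E:|f_j|\le\delta/2\text{ for all }j\},\qquad I=\int_K\prod_j\cos\pi f_j\ud f,\qquad W(f)=\sum_j(1-\tau_j^2)\|f_j\|^2 .\]
By Lemma \ref{spanning}, $K$ is bounded and maps injectively into $\T$. Write $|\tau|^2=\sum_j\tau_j^2$. On $K$ we have $\Gamma_j(f_j)\le e^{\varepsilon\tau_j^2}\cos\pi f_j$, so $K$ contributes at most $Ie^{\varepsilon|\tau|^2}$ to the integral. We will prove that if $a$ vanishes on a rich subfamily, then
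\begin{equation}\label{far}
\int_{\T\setminus K}\prod_j\Gamma_j(f_j)\ud f\le b^{-5}Ie^{2\varepsilon|\tau|^2}.
\end{equation}
For such $a$, richness gives
\begin{equation}\label{W_rich}
m\ell\,\sigma(f)^2\le\varepsilon_0(W(f)+1).
\end{equation}

\medskip
\emph{Division into cells.} Choose independent numbers $\rho_j$, uniform on $[\delta/4,\delta/2]$. For each $j$, cut $\R$ at all points congruent modulo 1 to $\pm(\rho_j+p\delta/2)$, where $p\ge0$ is an integer and $\rho_j+p\delta/2<1/2$. The resulting intervals have length at most $\delta$. A \emph{cell} is a nonempty subset of $\cP_E$ obtained by prescribing the interval that contains $f_j$, for every $j$. Cells are convex, and they are permuted by translations from $\Lambda_E$. We call the cell containing $0$, and its translates, \emph{central}. The cell containing $0$ lies in $K$, and it contains every $f$ with $\max|f|<\delta/4$.

\medskip
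\emph{The contribution of one cell.} Suppose that $|y-y'|\le\delta$, and put $d=(y-y')/2$ and $\bar y=(y+y')/2$. By the inequality of arithmetic and geometric means,
\begin{align*}
\Gamma_j(y)\Gamma_j(y')&\le1-(1-\tau_j^2)\big(\sin^2\pi d+\cos(2\pi d)\sin^2\pi\bar y\big)\\
&\le\cos^2(\pi d)\exp\big(2\varepsilon\tau_j^2-2(1-\tau_j^2)\|\bar y\|^2\big).
\end{align*}
The second line uses $\tan^2\pi d\le2\varepsilon$, $\cos2\pi d\ge1/2$ and $|\sin\pi\bar y|\ge2\|\bar y\|$. If $f$ and $f'$ belong to a cell $Z$, then $(f-f')/2\in K$ and $(f+f')/2\in Z$. Thus
\[ \Big(\prod_j\Gamma_j(f_j)\Gamma_j(f_j')\Big)^{1/2}\le\exp\Big(\varepsilon|\tau|^2-\inf_ZW\Big)\prod_j\cos\frac{\pi(f_j-f_j')}2 .\]
The Pr\'ekopa--Leindler inequality \cite{gardner} states that if nonnegative integrable functions satisfy $F_3(\frac{z+z'}2)\ge\sqrt{F_1(z)F_2(z')}$ for all $z,z'$, then $\int F_3\ge(\int F_1\int F_2)^{1/2}$. We apply it to $\one_Z\prod_j\Gamma_j$ and the reflection of this function in the origin, and find that
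\begin{equation}\label{one_cell}
\int_Z\prod_j\Gamma_j(f_j)\ud f\le I\exp\Big(\varepsilon|\tau|^2-\inf_ZW\Big).
\end{equation}

\medskip
\emph{Counting the cells.} If $W(f)<20\ell$, then \eqref{W_rich} gives $m\sigma(f)^2\le21\varepsilon_0\le c_{\delta/8}$. By Lemma \ref{covering}(i), $f$ then lies in a central cell.

For an integer $T\ge0$, let $n_T$ be the number of cells, modulo $\Lambda_E$, that meet $\mathcal F_T=\{f:W(f)<T+1\}$. By \eqref{W_rich} and Lemma \ref{covering}(ii), every member of $\mathcal F_T$ is $\delta'$-close to one of at most $2e^{(T+2)/4}$ members $f^*$ of $\mathcal F_T$. These do not depend on the $\rho_j$. The cut points have intensity at most $4/\delta$, so the interval $[f_j^*-\delta',f_j^*+\delta']$ meets on average at most $1+8\delta'/\delta$ intervals of the $j$th partition. It meets exactly one if $\|f_j^*\|<\delta/8$. Moreover,
\[ \#\{j:\|f_j^*\|\ge\delta/8\}\le|\tau|^2+64\delta^{-2}W(f^*). \]
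By independence and the choice of $\delta'$, we have $\E n_T\le2e^{(T+2)/4}e^{\varepsilon|\tau|^2+(T+1)/4}$. By \eqref{one_cell}, the left side of \eqref{far} is at most $Ie^{\varepsilon|\tau|^2}\sum_{T\ge19\ell}n_Te^{-T}$ for every choice of the $\rho_j$. Taking expectations proves \eqref{far}.

\medskip
\emph{Completion of the proof.} With $a=0$, \eqref{inversion} and \eqref{far} show that the proportion of balanced signings is at least $(1-b^{-5})I$. By Fourier inversion again, the functional $f\mapsto\sum_j\xi_jf_j$ takes any prescribed value for a proportion at most $\int_\T\prod_j|\cos\pi f_j|\ud f\le(1+b^{-5})I$ of all signings. This functional is determined by its values on at most $v^s$ monomials, each of which is an integer in $[-b,b]$. Hence $(1+b^{-5})I\ge(2b+1)^{-v^s}$, which gives the stated number of balanced signings.

Now let $\xi$ be a uniform balanced signing. Whenever $a$ vanishes on a rich subfamily, \eqref{inversion} and \eqref{far} give
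\[ \E e^{a\cdot\xi}\le(1+b^{-4})\prod_j\cosh(a_j)\,e^{2\varepsilon\tanh^2a_j}. \]
Partition $S$ into five rich parts. For an arbitrary $a\in\R^S$, let $a^{(p)}$ be $a$ with the coordinates in the $p$th part set to zero, so that $\sum_pa^{(p)}=4a$. By H\"older's inequality and \eqref{cosh},
\[ \E e^{\frac34a\cdot\xi}\le\prod_{p=1}^5\Big(\E e^{\theta a^{(p)}\cdot\xi}\Big)^{1/5}\le(1+b^{-4})\prod_j(\cosh a_j)^{3/4}. \]
This implies \eqref{subgaussian}, since $\cosh a\le e^{a^2/2}$. It is also \eqref{moment} for $y_j=\tanh a_j$, and the values $y_j=\pm1$ follow by continuity.
\end{proof}

\section{A Criterion for Richness}\label{S:rich}

Our partial blocks will not be independent, but they will satisfy a bound on exponential moments. The next lemma shows that such a bound implies richness. In place of a union bound over $f$, it uses the change-of-measure (or PAC-Bayesian) method, which Oliveira \cite{oliveira} applied to the lower tails of random quadratic forms.

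\begin{lemma}\label{criterion}
There is a constant $C_1$ such that the following holds whenever $C_1m\ell^2\le R\le b$. Let $(A_j)_{j\in S}$ be a random family of at most $b$ traces, defined on an event $\mathcal G$. Suppose that every function $\chi$ from traces to $[0,1]$ satisfies
\begin{equation}\label{laplace}
\E\Big[\one_{\mathcal G}\exp\Big(-\sum_{j\in S}\chi(A_j)\Big)\Big]\le4e^{-R\bar\chi},
\end{equation}
where $\bar\chi$ is the average of $\chi(A\cap E)$ over $\Omega$. Then the probability that $\mathcal G$ holds and $S$ is not rich is at most $b^{-3}$.
\end{lemma}

\begin{proof}
Let $\eta$ range over the numbers $2^{-i}$ with $1\le i\le\lceil\log_2b\rceil$. For each $\eta$, put $\rho^2=\eta^2/(100m\ell)$. Then $\Pr(|\rho G(A)|\ge\eta/4)\le1/b$ for every $A$.

We define a probability measure $\nu$ on triples consisting of a frame, a polynomial $f^\circ$ modulo $\Lambda$, and an element $\gamma$ of $\cP$. The frame is uniform. Independently for each ballot set $J$, the coordinate $\Delta_Jf^\circ$ is $0$ with probability $1-1/(2m)$, and otherwise it is uniform on $M_{|J|}^{-1}\Z/\Z$. Finally $\gamma=\rho G$, independently. Given the frame, each $q$-sparse $f^\circ$ has probability at least $\frac12b^{-3q}$. To a triple we associate the function
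\[ \chi(B)=\Pr_{A\in\Omega}\big(\|(f^\circ+\gamma)(A)\|\ge\eta/2\ \big|\ A\cap E=B\big). \]
By \eqref{laplace} and Markov's inequality, we may discard a part of $\mathcal G$ of probability at most $b^{-3}$ and assume that for every $\eta$,
\begin{equation}\label{prior}
\E_\nu\exp\Big(R\bar\chi-\sum_j\chi(A_j)\Big)\le b^5 .
\end{equation}
We show that \eqref{prior} implies richness.

Let $f\in\cP_E$ and $\sigma=\sigma(f)$. Define a second measure $\nu'$ by choosing a uniform frame among those given by Lemma \ref{structure}, writing $f=f^\circ+\varphi$, and setting $\gamma=\varphi+\rho G$. Its relative entropy with respect to $\nu$ satisfies
\[ D(\nu'\,|\,\nu)\le2\log2+Cm\ell\sigma^2+C\sigma^2/\rho^2\le C(1+m\ell\sigma^2/\eta^2). \]
The entropy inequality $\E_{\nu'}Y\le\log\E_\nu e^Y+D(\nu'\,|\,\nu)$ and \eqref{prior} now give
\[ R\,\E_{\nu'}\bar\chi\le\E_{\nu'}\sum_j\chi(A_j)+C(\ell+m\ell\sigma^2/\eta^2). \]
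Under $\nu'$ we have $f^\circ+\gamma\equiv f+\rho G$ modulo $\Lambda$. Therefore $\E_{\nu'}\bar\chi\ge\alpha_\eta/2$, where $\alpha_\eta=\Pr(\|f(A)\|\ge\eta)$. Since $f$ depends only on the trace, we also have
\[ \E_{\nu'}\sum_j\chi(A_j)\le\#\{j:\|f_j\|\ge\eta/4\}+1\le16Q_S(f)/\eta^2+1 .\]
Hence $R\alpha_\eta\eta^2\le C(Q_S(f)+\eta^2\ell+m\ell\sigma^2)$. We sum over $\eta$ and use $\sigma^2\le b^{-2}+4\sum_\eta\alpha_\eta\eta^2$ to obtain
\[ R\sigma^2\le C\ell\,(Q_S(f)+1)+Cm\ell^2\sigma^2 .\]
If $C_1$ is large, the last term is at most $R\sigma^2/2$. Then $m\ell\sigma^2\le(2C/C_1)(Q_S(f)+1)$, and $S$ is rich.
\end{proof}

\section{The Rounding Process}\label{S:process}

In this section $\lambda$ is admissible and
\begin{equation}\label{r_large}
r\ge C_2\,m\ell^2
\end{equation}
for a large constant $C_2$. Put $H=\lceil5\log_2b\rceil$. Color the indices $1,\dots,b$ with eleven colors, using each color at least $b/12$ times.

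The process starts with $b$ empty blocks and has one round for each point $x=1,\dots,v$. In round $x$, we define $E$, $u$ and the weights $w_j$ as in the introduction. We modify the weights until each is 0 or 1, and we then add $x$ to the blocks of weight 1. The modifications preserve \eqref{row_equations}, and they never change a weight that starts at 0 or 1. Consequently the condition on subsets of $E$ passes to the next round, and the new weights again lie in $[0,1]$. If the process finishes, its output is an incidence matrix of a $t$-$(v,k,\lambda)$ design.

In the last round $u=1$, and there is nothing to modify. For $x<v$ we use the preceding sections with $V=[v]\setminus\{x,x+1\}$. Let $U$ denote the set of indices $j$ with $0<w_j<1$ at the current moment. For $j\in U$ we have $0\le\kappa-|B_j|\le u-2$, so $B_j$ is a trace. By \eqref{row_equations}, admissibility and Lemma \ref{saturation},
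\begin{equation}\label{integrality}
\sum_{j\in U}w_j\,g(B_j)\in\Z\qquad\text{for all }g\in\Lambda_E .
\end{equation}
To perform a \emph{check}, we test whether, for each color, the traces $B_j$ with $j\in U$ of that color form a rich family. If a check fails, the process aborts.

\medskip
\emph{Removing one binary digit.} Suppose that a check has just succeeded and that all weights lie in $2^{-h}\Z$, where $h\ge1$. Let $D\subset U$ be the set of $j$ for which $2^hw_j$ is odd. Multiplying \eqref{integrality} by $2^h$ shows that $D$ is even. Choose $S\subset U$, by some fixed rule, as follows. It contains all indices of colors 1 to 5, and exactly those indices of colors 6 to 10 that are not in $D$. Its indices of color 11 are chosen to make $S$ even, which is possible by Lemma \ref{spanning}.

Both $S$ and the symmetric difference $S'=S\triangle D$ satisfy the hypotheses of Proposition \ref{balancing}. A \emph{move} on $S$ adds $2^{-h}\xi_j$ to $w_j$ for each $j\in S$, where $\xi$ is a uniform balanced signing of $S$. We make a move on $S$ and then a move on $S'$. After the first move, the odd multiples of $2^{-h}$ are exactly the weights indexed by $S'$. Thus the weights remain in $[0,1]$ throughout, and they end in $2^{1-h}\Z$. Since the signings are balanced, \eqref{row_equations} is preserved.

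\medskip
\emph{A complete round.} We begin with a check. By \eqref{integrality} and Lemma \ref{spanning}, the linear system $\sum_{j\in U}z_jf(B_j)=\sum_{j\in U}w_jf(B_j)$, $f\in\cP_E$, has an integer solution $z$. Its solutions with dyadic rational entries are therefore dense among its real solutions. We replace $w$ by one of them, changing each weight by at most $2^{-H}$. We then remove all digits beyond the $H$th as above, using any fixed choice of balanced signings. This \emph{preliminary adjustment} is deterministic. It changes each weight by at most $3\cdot2^{-H}\le3b^{-5}$ in total, and the weights in $U$ start in $[1/v,1-1/v]$, so $U$ does not change while it is carried out. Finally, for $h=H,\dots,1$, we perform a check and remove the $h$th digit by two random moves.

\medskip
There are at most $2vH$ random moves and $v(H+1)$ checks in all. At any moment of round $x$, let $\mu_j$ be the distribution of the $k$-set obtained from $B_j$ by adding $x$ with probability $w_j$, and then adding a uniformly random set of later points of the required size. The distribution $\mu_j$ at the end of a round agrees with $\mu_j$ at the start of the next. Initially it is the uniform distribution $\mu$ on the $k$-subsets of $[v]$, and at the end it is concentrated on the $j$th block.

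\begin{lemma}\label{domination}
Let $F_1,\dots,F_b$ be nonnegative functions on the $k$-subsets of $[v]$. Fix a moment in the schedule of the process, and let $\mathcal G$ be the event that it is reached without aborting. At that moment,
\[ \E\Big[\one_{\mathcal G}\prod_j\mu_j(F_j)^{3/4}\Big]\le2\prod_j\mu(F_j)^{3/4},\qquad
\E\Big[\one_{\mathcal G}\prod_j\mu_j(F_j)\Big]\le2b^{4v^tH}\prod_j\mu(F_j). \]
\end{lemma}

\begin{proof}
Within a round, $\mu_j(F_j)$ is a nonnegative affine function of $w_j\in[0,1]$. A random move therefore multiplies it by $1+y_j\xi_j$, where $y_j\in[-1,1]$ is determined before the move. By \eqref{moment}, a move multiplies the first expectation by at most $1+b^{-4}$. Independent uniform signs would preserve the second expectation, and the law of $\xi$ has density at most $b^{2v^s}$ with respect to theirs. So a move multiplies the second expectation by at most $b^{2v^s}$. A preliminary adjustment multiplies each $\mu_j(F_j)$ by at most $1+3vb^{-5}$. Both bounds follow from $(1+b^{-4})^{2vH}(1+3vb^{-5})^{bv}\le2$.
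\end{proof}

\begin{prop}\label{success}
The process aborts with probability at most $1/4$.
\end{prop}

\begin{proof}
Fix a check in round $x$ and a color class $\mathcal C$. Let $\mathcal G$ be the event that this check is reached. We will verify \eqref{laplace} for the family $U\cap\mathcal C$, with $R=cr$. Given $\chi$, extend it by zero to the subsets of $E$ that are not traces, and define
\[ Y=\sum_{j\in\mathcal C}\chi(B_j)\,w_j(1-w_j). \]
Let $\mathcal G_0$ be the event that round $x$ is reached, and let $Y_0$ be the value of $Y$ at the start of that round.

We first estimate $Y_0$. For a $k$-set $B$, put $F(B)=1-\chi(B\cap E)\,\one[x\in B,\ x+1\notin B]$. At the start of the round,
\[ \mu_j(F)=1-\frac u{u-1}\chi(B_j)w_j(1-w_j)\ge\exp\big(-4\chi(B_j)w_j(1-w_j)\big). \]
Also $\mu(F)=1-\frac{k(v-k)}{v(v-1)}\bar\chi\le\exp(-k\bar\chi/2v)$. We apply Lemma \ref{domination} with $F_j=F$ for $j\in\mathcal C$ and $F_j=1$ otherwise. Since $r=bk/v$, this gives
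\begin{equation}\label{start_of_round}
\E\big[\one_{\mathcal G_0}e^{-3Y_0}\big]\le2e^{-r\bar\chi/32}.
\end{equation}

After the preliminary adjustment, $Y\ge Y_0/2$. Consider next a random move on a set $S$ with step $2^{-h}$, where $h\ge2$. It changes $Y$ to
\[ Y'=Y+2^{-h}\sum_{j\in S\cap\mathcal C}\chi(B_j)(1-2w_j)\xi_j-4^{-h}\sum_{j\in S\cap\mathcal C}\chi(B_j). \]
Every $j\in S$ has $w_j(1-w_j)\ge\frac34\,2^{-h}$, so $4^{-h}\sum_{j\in S\cap\mathcal C}\chi(B_j)\le\frac43\,2^{-h}Y$. For $0<a\le1/2$, it follows from \eqref{subgaussian} that, conditionally on the past,
\[ \E e^{-aY'}\le(1+b^{-4})\exp\big(-aY+\tfrac43(a+a^2)2^{-h}Y\big)\le(1+b^{-4})\exp\big(-a(1-2^{1-h})Y\big). \]
Within a round, all moves that precede a check have $h\ge2$. Put $c_0=\frac14\prod_{h\ge2}(1-2^{1-h})^2$, which is positive. We iterate the last inequality backward from the check, and then apply Jensen's inequality and \eqref{start_of_round}. This shows that at the check,
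\[ \E\big[\one_{\mathcal G}e^{-Y/2}\big]\le2\,\E\big[\one_{\mathcal G_0}e^{-c_0Y_0}\big]\le4e^{-c_0r\bar\chi/96}. \]
Since $Y/2\le\sum_{j\in U\cap\mathcal C}\chi(B_j)$, we have proved \eqref{laplace} with $R=c_0r/96$.

By \eqref{r_large}, Lemma \ref{criterion} applies. Summing over checks and colors, we see that the probability of aborting is at most $11v(H+1)b^{-3}\le1/4$.
\end{proof}

\section{Proof of Main Theorem}\label{S:proof}

\begin{proof}[Proof of Theorem \ref{main}]
Write $N=\binom vk$. The bound $\Psi\le N^b$ is trivial. We first suppose that $v$ is large in terms of $t$.

Put $L=\lambda/k^s$. By \eqref{lambda_i}, $r\ge\lambda(v/k)^s\ge Lm$. Also $\ell\le\log L+2t\log v$. The hypothesis $L\ge C\log^2v$ therefore implies \eqref{r_large} when $C$ is large. By Proposition \ref{success}, the process produces a design with probability at least $3/4$.

Fix an incidence matrix, and let $F_j$ be the indicator function of its $j$th block. By the second bound in Lemma \ref{domination}, this matrix is produced with probability at most $2b^{4v^tH}N^{-b}$. Hence
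\[ \Psi\ge\tfrac38N^bb^{-4v^tH}\ge N^b\exp(-Cv^t\log^2b). \]

Next fix indices $i\ne j$ and a $k$-set $B$. By the first bound in Lemma \ref{domination}, the process finishes with $B_i=B_j=B$ with probability at most $2N^{-3/2}$. It therefore finishes with a repeated block with probability at most $b^2N^{-1/2}$. If $b\le\frac12N^{1/4}$, this is at most $1/4$, and some output is simple.

It remains to treat bounded $v$. There is nothing to prove unless $v\ge2k>k+t$. In that range, by \cite{gj,wilson73}, every admissible index is realized by an assignment of integer multiplicities, possibly negative, to the $k$-sets. We apply this to the remainder of $\lambda$ modulo $\binom{v-t}{k-t}$, and add the appropriate number of copies of every $k$-set. All multiplicities are then $b/N+O(1)$, and they are positive when $C$ is large. By Stirling's formula the blocks have at least $N^bb^{-O(1)}$ distinct orderings. The condition $b\le\frac12N^{1/4}$ cannot hold for bounded $v$ when $C$ is large.
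\end{proof}

\begin{proof}[Proof of Corollary \ref{examples}]
In (i), every $\lambda$ is admissible. In (ii), we have $v=2k$ and $\lambda_i=b\prod_{a=0}^{i-1}(k-a)/(2k-a)$. Each denominator factor with $a$ even is twice a numerator factor. All the $\lambda_i$ are thus integers when $b$ is a multiple of $2^t\prod_{a<t,\ a\text{ odd}}(v-a)$, which is $O(v^{\lfloor t/2\rfloor})$. Choose the least such $b$ exceeding a large constant times $v^{t-1}\log^2v$, and apply Theorem \ref{main}.
\end{proof}

\section{The Range of the Index}\label{S:range}

For BIBDs, consider $(v,k,\lambda)=(4q^2,\,2q^2-q,\,(q-1)^2)$ with $q\ge2$. These parameters are admissible, with $r=(q-1)(2q-1)$ and $b=4q(q-1)$. Fisher's inequality $b\ge v$ fails, so there is no design, although $\lambda\sim k/2$. Thus for $t=2$ the hypothesis of Theorem \ref{main} cannot be weakened to $\lambda\ge k/3$.

For larger $t$, special constructions give designs below our range. When $k$ is proportional to $v$, however, they are too few for \eqref{logcount} to hold.

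\begin{prop}\label{converse}
Fix $t\ge2$ and $\delta>0$. There is $c=c(\delta)>0$ such that if $v\to\infty$ with $\delta v\le k\le v/2$ and $\lambda=o(k^{t-1})$, then eventually $\Psi\le\binom vk^{(1-c)b}$.
\end{prop}

\begin{proof}
Let $E$ consist of the first $\lfloor v/2\rfloor$ points, and put $N=\binom vk$. By Stirling's formula, there is $a=a(\delta)>0$ such that each of $E$ and $[v]\setminus E$ has at most $N2^{-av}$ subsets of size at most $k$. To each $B\subset E$ associate the vector of the values $x_J(B)$, for $J\subset E$ with $|J|\le s$.

Suppose that the vectors of a family of subsets of $E$ lie in a space of dimension at most $b$. If the family shatters a set of size $d$, then $\binom ds\le b=o(v^s)$, so $d=o(v)$. By the Sauer--Shelah lemma, the family has $2^{o(v)}$ members.

Given a design, let $b-\rho$ be the rank of the vectors of the sets $B_j\cap E$. Suppose first that $\rho\ge ab$. We specify $b-\rho$ blocks whose vectors form a basis, together with their positions. Every other block then has at most $2^{o(v)}N2^{-av}$ possibilities. There are thus at most $N^b2^{-a^2vb+o(vb)}$ such matrices.

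Suppose next that $\rho<ab$. There are at most $(N2^{-av})^b$ choices for the rows indexed by $E$. Each remaining row is a 0-1 solution of the equations $\sum_{j:J\subset B_j}z_j=\lambda_{|J|+1}$ for $J\subset E$ and $|J|\le s$. These have rank $b-\rho$, so there are at most $2^\rho$ such solutions. This gives at most $N^b2^{-ab\lfloor v/2\rfloor}$ matrices. Since $N\le2^v$, the result follows.
\end{proof}

\section{Conclusion}

Our approach keeps the random walk and the Fourier inversion of \cite{dll,klp,montgomery}, with two changes. First, the walk is used to choose a single row, which lowers its dimension from $\binom vt$ to about $\binom v{t-1}$. Second, the central part of the integral is never evaluated. We use only that its integrand is positive and that it dominates the other parts. This is what allows the number of steps to come within a factor $\log^2b$ of the dimension.

The price is that we determine $\Psi$ only on a logarithmic scale, and an asymptotic formula throughout the range of Theorem \ref{main} is not proved here. We have also kept $t$ fixed, and we do not obtain an efficient algorithm. It would be interesting to know whether $\log^2v$ can be replaced by a power of $\log k$, and whether admissibility remains sufficient for some $\lambda$ well below $k^{t-1}$ when $t\ge3$ and $k$ is proportional to $v$.

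\end{document}
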